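\documentclass[a4paper,11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\He}{\mathbb{H}}
\newcommand{\Hek}{\mathbb{H}^{k}}
\newcommand{\Rk}{\mathbb{R}^{2k}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\Car}{\operatorname{Car}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
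\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\begin{document}

\title[Quantitative rectifiability in low codimension]{Quantitative rectifiability in low codimension in the Heisenberg groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider Ahlfors regular subsets of the Heisenberg group $\Hek$ with any codimension $1\le m\le k$. We show that sets with big pieces of intrinsic Lipschitz graphs (BPiLG) satisfy the bilateral weak geometric lemma (BWGL) and the strong geometric lemma, both with optimal exponents. We also prove a converse: BWGL holds if and only if the set has big pieces of sets with BPiLG.
\end{abstract}

\maketitle

\section{Introduction}

The rectifiability of a subset of the Heisenberg group $\Hek$ can be quantified by asking that it contain large parts of intrinsic Lipschitz graphs, or that it be close to vertical planes at most locations and scales. This paper relates the two points of view in every codimension $m$ with $1\le m\le k$.

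The Euclidean model is the theory of G.~David and S.~Semmes~\cite{DS1,DS2}. For Ahlfors regular subsets of $\R^n$, the bilateral weak geometric lemma, the strong geometric lemma and the existence of a corona decomposition are equivalent. They hold exactly when the set has big pieces of sets with big pieces of Lipschitz graphs~\cite{DS2,AS}.

Intrinsic Lipschitz graphs are due to B.~Franchi, R.~Serapioni and F.~Serra Cassano~\cite{FSSC}. In codimension one, following~\cite{CFO,NY,FOR}, S.~Rigot~\cite{R} proved that sets with big pieces of intrinsic Lipschitz graphs (BPiLG) satisfy the bilateral weak geometric lemma (BWGL). V.~Chousionis, S.~Li and R.~Young then obtained the strong geometric lemma for graphs of codimension one, with exponent $2$ if $k\ge2$~\cite{CLY1} and with the optimal exponent $4$ if $k=1$~\cite{CLY2,CLY3}. By~\cite{BHHLN} these properties pass to sets with a corona decomposition. In the other direction, corona decompositions and big pieces were constructed in~\cite{NY,FOR} for sets that separate $\Hek$ in a quantitative way. Sets of dimension at most $k$, which are modelled on horizontal planes, are treated in~\cite{FPZ,CFZ}. In codimension $2\le m\le k$, D.~Vittone~\cite{V} proved Rademacher's theorem, but we know of no quantitative version of it. This gap is pointed out in the introduction of~\cite{CLY3}.

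Throughout the paper we set $D=2k+2-m$ and, for $\epsilon\in(0,1)$,
\[
s=\begin{cases}2&\text{if } m<k,\\ 4&\text{if } m=k,\end{cases}
\qquad
\gamma_D(\epsilon)=\begin{cases}\epsilon^{-4}&\text{if } D=3,\\ \epsilon^{-4}\log^4(2/\epsilon)&\text{if } D=4,\\ \epsilon^{-D}&\text{if } D\ge5.\end{cases}
\]
The values $D=3$ and $D=4$ occur only for $k=m=1$ and $k=m=2$. The terms in the following statement are explained in Definitions~\ref{def:BP}, \ref{def:GL}, \ref{def:BWGL} and~\ref{def:corona}.

\begin{theorem}\label{thm:main}
Let $1\le m\le k$ and let $E\subset\Hek$ be Ahlfors regular with dimension $D$. The following are equivalent:
\begin{itemize}
\item[$(i)$] for some $j\ge1$, $E$ has $j$ times iterated big pieces of intrinsic Lipschitz graphs,
\item[$(ii)$] $E$ satisfies BWGL,
\item[$(iii)$] $E$ satisfies BWGL with Carleson constants $C\gamma_D(\epsilon)$ for some $C>0$,
\item[$(iv)$] $E$ has a corona decomposition by intrinsic Lipschitz graphs,
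\item[$(v)$] condition $(i)$ holds with $j=2$.
\end{itemize}
These conditions imply the strong geometric lemma with exponent $s$.
\end{theorem}

The results of~\cite{R} give $(i)\Rightarrow(ii)$ for $m=1$. To our knowledge this implication and the strong geometric lemma are new for $m\ge2$, even for graphs, while $(ii)\Rightarrow(iii),(iv),(v)$ are new for every $m$. Neither $s$ nor the power of $1/\epsilon$ in $\gamma_D$ can be lowered, and for $D\ge5$ the bound $\gamma_D$ is optimal up to a constant, see Section~\ref{subsect:sharp}.

The proof has three steps. The first is the strong geometric lemma for graphs, Theorem~\ref{thm:GL-graphs}. An inequality of Korn type reduces it to an estimate in the vertical direction, which can be checked on slices. For $m=k$ we apply the theorem of~\cite{CLY3} on these slices. The second step derives BWGL with the bound $\gamma_D$, and shows that Rigot's stability argument can be run without losing this bound. The third step is the converse, Theorem~\ref{thm:corona}. It rests on a notion of area defined by projecting along all horizontal subgroups of dimension $m$.

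Section~\ref{sect:prelim} fixes the notation and Section~\ref{sect:graphs} collects what we need about intrinsic Lipschitz graphs. The three steps occupy Sections~\ref{sect:GL}, \ref{sect:BWGL} and~\ref{sect:corona}. They are put together in Section~\ref{sect:final}.

\section{Preliminaries}\label{sect:prelim}

We use the model $\Hek=\Rk\times\R$ with the product
\[
(v,t)\cdot(v',t')=(v+v',t+t'+\omega(v,v')/2),
\]
where $\omega(v,v')=\sum_{j=1}^k(v_jv'_{j+k}-v_{j+k}v'_j)$. The dilations are $\delta_r(v,t)=(rv,r^2t)$, the Kor\'anyi norm is $\|(v,t)\|=(|v|^4+16t^2)^{1/4}$, and $d(p,q)=\|q^{-1}\cdot p\|$. Open balls $B(p,r)$ and the Hausdorff measure $\calH^D$ refer to $d$. We write $\pi(v,t)=v$.

Let $\calG$ be the Grassmannian of linear subspaces of $\Rk$ with codimension $m$. The distance $\angle(W,W')$ on $\calG$ is the operator norm of the difference of the orthogonal projections. A \emph{vertical plane} is a set $P=(v+W)\times\R$ with $W\in\calG$. We call $W$ its direction and denote the set of vertical planes by $\calV$. Note that $\dist(p,P)$ is the Euclidean distance from $\pi(p)$ to $\pi(P)$. Lebesgue measure on a vertical plane is denoted by $|\cdot|$. For $p\in P$ we have $|P\cap B(p,r)|=cr^D$ with $c=c(k,m)$.

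A nonempty closed set $E\subset\Hek$ is \emph{Ahlfors regular} (always with dimension $D$) if for some $C\ge1$ the measure $\mu=\calH^D|_E$ satisfies $C^{-1}r^D\le\mu(B(p,r))\le Cr^D$ for all $p\in E$ and $r>0$. For $f\ge0$ on $E\times(0,\infty)$ we set
\[
\Car(f)=\sup_{p\in E,\,R>0}R^{-D}\int_0^R\int_{B(p,R)}f(q,r)\,d\mu(q)\,\frac{dr}r.
\]

Such a set carries a system of dyadic cubes $\Delta=\bigcup_{j\in\Z}\Delta_j$, see~\cite{Ch,DS2,HK}. Each $\Delta_j$ is a Borel partition of $E$ that refines $\Delta_{j+1}$. For $Q\in\Delta_j$ we set $\ell(Q)=2^j$. We have $\diam Q\le\ell(Q)$ and $E\cap B(p_Q,c_0\ell(Q))\subset Q$ for some $p_Q\in Q$. Moreover, for $0<\tau\le1$,
\begin{equation}\label{e:boundary}
\mu\big(\{p:\ \dist(p,Q)\le\tau\ell(Q),\ \dist(p,E\setminus Q)\le\tau\ell(Q)\}\big)\le C\tau^{c_1}\mu(Q).
\end{equation}
Cubes of different generations are regarded as distinct, and $Q\subset R$ is understood to include $\ell(Q)\le\ell(R)$. A family $\calA\subset\Delta$ satisfies a \emph{Carleson packing condition} if $\sum_{Q\in\calA,\,Q\subset R}\mu(Q)\le C\mu(R)$ for all $R\in\Delta$.

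Unless stated otherwise, positive constants $c$, $C$, and those implicit in $\lesssim$ and $\approx$, depend only on $k$ and on the regularity, Lipschitz and big pieces constants of the sets involved.

\section{Intrinsic Lipschitz graphs}\label{sect:graphs}

\subsection{Definitions}
Let $\calL$ be the set of $m$-dimensional subspaces $L\subset\Rk$ that are isotropic, meaning that $\omega$ vanishes on $L\times L$. We identify $L$ with the subgroup $L\times\{0\}$ and set $\V_L=L^\perp\times\R$. Each $p\in\Hek$ splits uniquely as $p=\Pi_L(p)\cdot y_L(p)$ with $\Pi_L(p)\in\V_L$ and $y_L(p)\in L$. Here $y_L(p)$ is the orthogonal projection of $\pi(p)$ on $L$.

\begin{definition}
Let $\lambda\in(0,1)$ and $L\in\calL$. A set $\Gamma$ is an intrinsic $(\lambda,L)$-Lipschitz graph, or just an intrinsic $\lambda$-Lipschitz graph, if $\Pi_L(\Gamma)=\V_L$ and
\begin{equation}\label{e:cone}
|y_L(p)-y_L(q)|\le\lambda\, d(p,q)\quad\text{for all }p,q\in\Gamma.
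\end{equation}
\end{definition}

For $m=1$ this is the definition in~\cite{R}. With $g=p^{-1}\cdot q$, condition~\eqref{e:cone} and the triangle inequality give $(1-\lambda)\|g\|\le\|\Pi_L(g)\|\le2\|g\|$. Conversely, a bound $|y_L(g)|\le\Lambda\|\Pi_L(g)\|$ implies $|y_L(g)|\le\lambda\|g\|$ with $\lambda=\lambda(\Lambda,k)<1$. This follows by homogeneity and compactness, since $|y_L(g)|=\|g\|$ only for $g\in L$. So the definition agrees with the usual one, and we may use the following extension theorem.

\begin{theorem}[{\cite[Theorem~1.5]{V}}]\label{thm:ext}
Every set satisfying~\eqref{e:cone} is contained in an intrinsic $(\lambda',L)$-Lipschitz graph, where $\lambda'<1$ depends only on $\lambda$ and $k$.
\end{theorem}

Let $\Gamma$ be an intrinsic $(\lambda,L)$-Lipschitz graph. For each $q\in\Hek$ there is a unique $F(q)\in L$ with $q\cdot F(q)\in\Gamma$. For $p\in\Gamma$ we have $|F(q)|\le d(q,p)+\lambda\,(d(p,q)+|F(q)|)$, and hence
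\begin{equation}\label{e:F}
|F(q)|\lesssim\dist(q,\Gamma).
\end{equation}

\subsection{Coordinates}
The unitary group acts on $\Hek$ by isometric automorphisms and acts transitively on $\calL$. So we may assume that $L$ is spanned by $e_{k+1},\dots,e_{k+m}$. Split $v\in\Rk$ into $x=(v_1,\dots,v_m)$, $y=(v_{k+1},\dots,v_{k+m})$ and the remaining coordinates $z\in\R^{2(k-m)}$, which are absent if $m=k$. We put $\xi=(x,z)$, write points of $\V_L$ as $w=(\xi,t)$, and set $[w,y]=w\cdot y$. Then
\[
[x,z,t,y]\cdot[x',z',t',y']=[x+x',z+z',t+t'+\omega(z,z')/2-\langle y,x'\rangle,y+y'].
\]
We have $\Gamma=\{[w,\varphi(w)]:w\in\V_L\}$ for a map $\varphi:\V_L\to\R^m$. If $p,p'\in\Gamma$ lie above $w,w'$, then
\begin{equation}\label{e:dist}
\begin{split}
|\varphi(w')-\varphi(w)|&\le d(p,p')\\
&\approx|\xi'-\xi|+\big|t'-t-\omega(z,z')/2+\langle\varphi(w),x'-x\rangle\big|^{1/2}.
\end{split}
\end{equation}
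Conversely, if the first expression in~\eqref{e:dist} is bounded by a multiple of the last one, then the graph of $\varphi$ is intrinsic Lipschitz. By~\eqref{e:dist}, $\varphi$ and $F$ are continuous, and $|\varphi(w)|\lesssim\|w\|$ if $0\in\Gamma$.

We identify $\Gamma$ with $\V_L$ through $\Pi_L$ and let $\sigma$ be the measure on $\Gamma$ that corresponds to Lebesgue measure. For $p=[x_0,z_0,t_0,y_0]$ the map
\[
\Theta_p(w)=\Pi_L(p\cdot w)=\big(x_0+x,\ z_0+z,\ t_0+t+\omega(z_0,z)/2-\langle y_0,x\rangle\big)
\]
preserves Lebesgue measure, and $\Pi_L(p\cdot q)=\Theta_p(\Pi_L(q))$. It follows that
\begin{equation}\label{e:proj-ball}
|\Pi_L(B(p,r))|\lesssim r^D\quad\text{for all }p\in\Hek,\ r>0,
\end{equation}
and that $\sigma(B(p,r))\approx r^D$ for $p\in\Gamma$. Thus $\Gamma$ is Ahlfors regular and $\sigma\approx\calH^D|_\Gamma$.

Given $p\in\Gamma$, $r>0$ and a function $g$ on $\Gamma$, set $g_{p,r}=g\circ\Theta_p\circ\delta_r$. The set $\delta_{1/r}(p^{-1}\cdot\Gamma)$ is the intrinsic $(\lambda,L)$-Lipschitz graph of $\varphi^{p,r}=(\varphi_{p,r}-y_0)/r$. To \emph{normalize} $(p,r)$ to $(0,1)$ means to replace $\Gamma$ by this graph.

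\subsection{Slices and the symmetric gradient}
Two kinds of slices can be read off from~\eqref{e:dist}. For $m=1$, slices of the first kind are the basis of~\cite{CLY1}.
\begin{itemize}
\item[(S1)] If $m<k$, then for fixed $x$ the map $\varphi(x,\cdot,\cdot)$ is $C$-Lipschitz on $\He^{k-m}$.
\item[(S2)] For fixed $x,z$ and a unit vector $e\in\R^m$, the function $u(h,t)=\langle e,\varphi(x+he,z,t)\rangle$ defines an intrinsic $\lambda'$-Lipschitz graph in $\He^1$, with $\lambda'=\lambda'(\lambda,k)$. The parameters $(h,t)$ give a $C$-bi-Lipschitz correspondence between this graph and the part of $\Gamma$ above the points $(x+he,z,t)$.
\end{itemize}

For an $\R^m$-valued map $\psi$, let $\calD\psi$ be the list of the distributions $\partial_{x_i}\psi_j+\partial_{x_j}\psi_i$ and $\partial_{z_l}\psi_j$. Let $H_\varphi$ be the corresponding list of the functions $-\varphi_i\varphi_j$ and $\frac12\omega(z,e_l)\varphi_j$, where $(e_l)$ is the standard basis of $\R^{2(k-m)}$. We set
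\[
G_\varphi=\calD\varphi+\partial_tH_\varphi.
\]

\begin{lemma}\label{lem:G}
The distribution $G_\varphi$ is a function with $\|G_\varphi\|_\infty\lesssim1$. Moreover $G_{\varphi^{p,r}}=(G_\varphi)_{p,r}$ for all $p\in\Gamma$ and $r>0$.
\end{lemma}

\begin{proof}
The entries of $G_\varphi$ are
\[
S_{ij}=\partial_{x_i}\varphi_j+\partial_{x_j}\varphi_i-\partial_t(\varphi_i\varphi_j)\quad\text{and}\quad Z_l\varphi_j,
\]
where $Z_l=\partial_{z_l}+\frac12\omega(z,e_l)\partial_t$ are the left-invariant horizontal vector fields of $\He^{k-m}$. The second assertion is the chain rule. In particular, composing with $\Theta_p$ adds $-y_{0,i}\partial_t\varphi_j-y_{0,j}\partial_t\varphi_i$ to $S_{ij}$, and subtracting $y_0$ from $\varphi$ cancels this term.

The entries $Z_l\varphi_j$ are bounded by (S1). For the $S_{ij}$, by polarization and Fubini's theorem, it suffices to bound $\partial_hu-\partial_t(u^2/2)$ for $u$ as in (S2). This bound is known, see~\cite{BCSC}, and we recall a proof.

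In the coordinates $[h,t,y]$ of $\He^1$ the left-invariant horizontal fields are $X=\partial_h-y\partial_t$ and $Y=\partial_y$. Choose $c>0$ with $\lambda'\sqrt{1+c^2}<1$. By~\eqref{e:cone}, an integral curve of $Y+c'X$ with $|c'|\le c$ meets the graph of $u$ at most once. By continuity in $c'$, if it meets the graph then it crosses from $\{y<u\}$ to $\{y>u\}$. The indicator $\chi$ of $\{y>u\}$ therefore satisfies $(Y\pm cX)\chi\ge0$ in the sense of distributions. Test this against $\zeta(h,t)\zeta_0(y)$, where $\zeta,\zeta_0\ge0$ are smooth with compact support and $\zeta_0=1$ on an interval containing $u(\operatorname{supp}\zeta)$. We get $c\,|\int(u\,\partial_h\zeta-\frac12u^2\partial_t\zeta)|\le\int\zeta$, as required.
\end{proof}

\subsection{Big pieces}

\begin{definition}\label{def:BP}
An Ahlfors regular set $E$ has big pieces of a class $\mathcal E$ if there is $\theta>0$ such that every ball $B(p,r)$ with $p\in E$ satisfies $\calH^D(E\cap\widetilde E\cap B(p,r))\ge\theta r^D$ for some $\widetilde E\in\mathcal E$. We say that $E$ has BPiLG, or BP$^1$iLG, if $\mathcal E$ can be taken to be the class of intrinsic $\lambda$-Lipschitz graphs for some $\lambda$. The iterated condition BP$^{j+1}$iLG means that $\mathcal E$ can be taken to consist of sets that have BP$^j$iLG with uniform constants, regularity constants included.
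\end{definition}

\section{Strong geometric lemma}\label{sect:GL}

\subsection{Definitions}
For $E$ Ahlfors regular, $p\in E$ and $r>0$, let
\[
\beta_E(p,r)=\inf_{P\in\calV}r^{-D-1}\int_{B(p,r)}\dist(q,P)\,d\mu(q).
\]

\begin{definition}\label{def:GL}
The set $E$ satisfies the strong geometric lemma with exponent $s'$ if $\Car(\beta_E^{s'})<\infty$.
\end{definition}

This section is devoted to the following result.

\begin{theorem}\label{thm:GL-graphs}
Every intrinsic $\lambda$-Lipschitz graph $\Gamma$ satisfies $\Car(\beta_\Gamma^s)\le C(k,\lambda)$.
\end{theorem}

The case $k=m=1$ is~\cite[Theorem~1.3]{CLY3}, and we take it as known. We keep the notation of Section~\ref{sect:graphs} and work with the numbers
\[
\Omega(p,r)=\Omega_\Gamma(p,r)=\inf_A\ r^{-D-1}\int_{B(p,r)}|y-A(\xi)|\,d\sigma,
\]
where $A$ ranges over the affine maps $\R^{2k-m}\to\R^m$. When $0\in\Gamma$, the set $\Pi_L(\Gamma\cap B(0,1))$ contains a fixed neighbourhood of $0$. By normalization and the equivalence of norms on affine maps,
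\begin{equation}\label{e:affine}
|A(\xi(p))|+r|\nabla A|\lesssim r^{-D}\int_{B(p,r)}|A(\xi)|\,d\sigma\quad\text{for }p\in\Gamma,\ r>0.
\end{equation}

\begin{lemma}\label{lem:Omega}
We have $\beta_\Gamma\approx\Omega\lesssim1$.
\end{lemma}

\begin{proof}
Only $\Omega\lesssim\beta_\Gamma$ needs a proof. Normalize $(p,r)$ to $(0,1)$. Given $P\in\calV$, write $\dist(\cdot,P)=|A_1\xi+A_2y-b|$, where the matrix $(A_1\ A_2)$ has $m$ orthonormal rows. Let $I=\int_{B(0,1)}\dist(\cdot,P)\,d\sigma$. For a unit vector $e\in\R^m$, \eqref{e:affine} gives $|A_1^Te|\lesssim I+|A_2^Te|$, while $|A_1^Te|^2+|A_2^Te|^2=1$. So either $I\gtrsim1\gtrsim\Omega(0,1)$, or $A_2$ is invertible with $\|A_2^{-1}\|\lesssim1$. In the second case $A(\xi)=A_2^{-1}(b-A_1\xi)$ shows that $\Omega(0,1)\lesssim I$.
\end{proof}

\subsection{An inequality of Korn type}
Let $U$ be the unit ball of $\R^{2k-m}$. Fix $\eta\in C_c^\infty(-1,1)$ and a radial $\rho\in C_c^\infty(U)$, both with integral $1$. Let $\rho^*\in C_c^\infty(U)$ be the radial function with $\nabla\rho^*(\xi)=-\xi\rho(\xi)$. With the notation $f_h=h^{m-2k}f(\cdot/h)$, we have
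\begin{equation}\label{e:heat}
\partial_h(\rho_h)=h\,\operatorname{div}\nabla(\rho^*_h).
\end{equation}
For a function $g$ on $\V_L$ let $\overline g(\xi)=\int g(\xi,t)\eta(t)\,dt$. For a function $f$ on $\R^{2k-m}$ let
\[
\calN(f)=\|f*\nabla\rho\|_{L^\infty(U)}+\int_0^1\|f*(\nabla\rho^*)_h\|_{L^1(U)}\,dh.
\]
This seminorm vanishes on constants, and $\calN(f)\lesssim\|f\|_{L^1(2U)}$.

Fix $K\approx1$ such that the part of $\Gamma$ above $\Theta_p(\delta_r(2U\times(-1,1)))$ lies in $B(p,Kr)$ for all $p\in\Gamma$ and $r>0$. We define
\begin{gather*}
\alpha_g(p,r)=\calN(\overline{g_{p,r}}),\qquad V(p,r)=r^{-D}\int_{B(p,Kr)}O(\cdot,r)\,d\sigma,\\
\text{where}\quad O((\xi,t),r)=r^{-3}\int_{|h|<2r^2}|\varphi(\xi,t+h)-\varphi(\xi,t)|\,dh.
\end{gather*}

\begin{proposition}\label{prop:Korn}
With $G=G_\varphi$, we have $\Omega\lesssim V+\alpha_G$ on $\Gamma\times(0,\infty)$.
\end{proposition}

\begin{proof}
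By Lemma~\ref{lem:G} we may normalize $(p,r)$ to $(0,1)$. Set $\psi=\overline\varphi$ and
\[
I(\xi)=\int_{-1}^1\int_{-1}^1|\varphi(\xi,t)-\varphi(\xi,t')|\,dt\,dt',
\]
so that $\int_{2U}I\le V(0,1)$. Since $\Pi_L(B(0,1))\subset U\times(-1,1)$, we have
\begin{equation}\label{e:K1}
\Omega(0,1)\lesssim V(0,1)+\inf_A\|\psi-A\|_{L^1(U)}.
\end{equation}

Next, $\calD\psi-\overline G=\int H_\varphi(\cdot,t)\eta'(t)\,dt$. As $\int\eta'=0$ and $|\varphi|\lesssim1$ on $2U\times(-1,1)$, this function is bounded by $CI$ on $2U$. Hence
\begin{equation}\label{e:K2}
\calN(\calD\psi)\lesssim\alpha_G(0,1)+V(0,1).
\end{equation}

Finally, each second derivative of $\psi$ is a linear combination of first derivatives of $\calD\psi$. This is clear if one of the variables is some $z_l$. Otherwise it is the classical identity behind Korn's inequality,
\[
2\partial_{x_i}\partial_{x_l}\psi_j=\partial_{x_i}(\calD\psi)_{lj}+\partial_{x_l}(\calD\psi)_{ij}-\partial_{x_j}(\calD\psi)_{il}.
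\]
It follows that $|\nabla^2(\psi*\rho)|\lesssim|\calD\psi*\nabla\rho|$ and, by~\eqref{e:heat}, that $|\partial_h(\psi*\rho_h)|\lesssim|\calD\psi*(\nabla\rho^*)_h|$. Write $\psi=\psi*\rho-\int_0^1\partial_h(\psi*\rho_h)\,dh$ and let $A$ be the first order Taylor polynomial of $\psi*\rho$ at $0$. We get $\|\psi-A\|_{L^1(U)}\lesssim\calN(\calD\psi)$, and we conclude with~\eqref{e:K1} and~\eqref{e:K2}.
\end{proof}

\subsection{Carleson estimates}

\begin{lemma}\label{lem:alpha}
For $g\in L^\infty(\sigma)$ we have $\alpha_g\lesssim\|g\|_\infty$ and $\Car(\alpha_g^2)\lesssim\|g\|_\infty^2$.
\end{lemma}

\begin{proof}
The number $\alpha_g(p,r)$ is a seminorm in $g$. It vanishes if $g$ is constant on $\Gamma\cap B(p,Kr)$, and it is at most $Cr^{-D}\int_{B(p,Kr)}|g|\,d\sigma$. After multiplying $g$ by the indicator of a ball, it is therefore enough to prove
\begin{equation}\label{e:square}
\int_0^\infty\|\alpha_g(\cdot,r)\|_{L^2(\sigma)}^2\,\frac{dr}r\lesssim\|g\|_{L^2(\sigma)}^2.
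\end{equation}
Take dyadic cubes on $\Gamma$ and expand $g=\sum_jg_j$ in martingale differences with respect to $\sigma$. The $g_j$ are orthogonal, and $g_j$ is constant on the cubes of $\Delta_{j-1}$ and has mean zero on those of $\Delta_j$. By the Cauchy--Schwarz inequality, \eqref{e:square} follows from
\begin{equation}\label{e:orth}
\|\alpha_{g_j}(\cdot,r)\|_{L^2(\sigma)}\lesssim\min(2^j/r,\,r/2^j)^c\,\|g_j\|_{L^2(\sigma)}.
\end{equation}

Let $r<2^j$. Then $\alpha_{g_j}(p,r)^2\lesssim\sum_Q\big|g_j|_Q\big|^2$, where we sum over the cubes $Q\in\Delta_{j-1}$ such that $B(p,Kr)$ meets both $Q$ and $\Gamma\setminus Q$. For a given $Q$, the set of such $p$ has measure $\lesssim(r/2^j)^{c_1}\sigma(Q)$, by~\eqref{e:boundary} and Ahlfors regularity. This gives~\eqref{e:orth}.

Let $r\ge2^j$, and normalize $(p,r)$ to $(0,1)$. By~\eqref{e:dist}, the rescaled cubes of $\Delta_j$ that meet $2U\times(-1,1)$ have Euclidean diameter $\lesssim 2^j/r$ in $\V_L$. For $h\le1$, the $L^1(U)$-valued map $(\xi,t)\mapsto\eta(t)(\nabla\rho^*)_h(\cdot-\xi)$ is bounded, is $C/h$-Lipschitz, and vanishes off $2U\times(-1,1)$. The same holds, with $h=1$, for the $L^\infty(U)$-valued map $\eta(t)\nabla\rho(\cdot-\xi)$. We use that $g_j$ has mean zero on each cube and undo the normalization, to get
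\[
\alpha_{g_j}(p,r)\lesssim\int_0^1\min\Big(1,\frac{2^j}{rh}\Big)dh\ \cdot\ r^{-D}\int_{B(p,Cr)}|g_j|\,d\sigma.
\]
The first factor is at most $2(2^j/r)^{1/2}$, and~\eqref{e:orth} follows.
\end{proof}

\begin{lemma}\label{lem:V}
We have $\Car(V^s)\lesssim1$.
\end{lemma}

\begin{proof}
By normalization it suffices to bound $I=\int_0^1\int_{B(0,1)}V^s\,d\sigma\,\frac{dr}r$ when $0\in\Gamma$.

Assume that $m<k$, so that $s=2$. The Cauchy--Schwarz inequality and Fubini's theorem give
\[
I\lesssim\int_{\|(\xi,t)\|\le C}\int_{|h|<2}|\varphi(\xi,t+h)-\varphi(\xi,t)|^2\,\frac{dh}{h^2}\,d\xi\,dt.
\]
Compactly supported Lipschitz functions $f$ on $\He^{k-m}$ satisfy the vertical versus horizontal Poincar\'e inequality~\cite{ANT,LN}
\begin{equation}\label{e:vh}
\int_\R\|f(\cdot,\cdot+h)-f\|_2^2\,\frac{dh}{h^2}\lesssim\sum_l\|Z_lf\|_2^2.
\end{equation}
Indeed, by group convolution we may take $f$ smooth. If $\hat f(z,\tau)$ is the Fourier transform in $t$, the left side is a multiple of $\int|\tau|\,\|\hat f(\cdot,\tau)\|_2^2\,d\tau$. Choose $l,l'$ with $[Z_l,Z_{l'}]=\partial_t$. Integration by parts in $z$ gives $|\tau|\,\|\hat f(\cdot,\tau)\|_2^2\le2\|\widehat{Z_lf}(\cdot,\tau)\|_2\|\widehat{Z_{l'}f}(\cdot,\tau)\|_2$, whence~\eqref{e:vh}. By (S1) we can apply~\eqref{e:vh} to $\varphi(x,\cdot,\cdot)$ times a fixed cutoff function, for each $|x|\le C$. This yields $I\lesssim1$.

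Assume now that $m=k$, so that $s=4$. Fix $i\in\{1,\dots,k\}$ and define $O_i$ like $O$, with $\varphi_i$ in place of $\varphi$. For $q\in\Gamma$, let $\Gamma_q$ be the slice of $\Gamma$ through $q$ on which the $x_j$, $j\ne i$, are constant. We equip it with the measure $d\sigma'=dx_i\,dt$. By (S2) it corresponds to an intrinsic Lipschitz graph $\Gamma^*\subset\He^1$, with $q$ corresponding to some $q^*$. Set $\Omega_i(q,r)=\Omega_{\Gamma^*}(q^*,r)$.

Changing $t$ by less than $2r^2$ preserves $\sigma'$, moves points of $\Gamma_q$ by $\lesssim r$, and does not change affine functions of $x_i$. Hence
\[
\int_{\Gamma_q\cap B(q,r)}O_i(\cdot,r)\,d\sigma'\lesssim r^3\,\Omega_i(q,Cr).
\]
We integrate over $q\in\Gamma\cap B(p,(K+1)r)$ and use Fubini's theorem, together with $\sigma'(\Gamma_q\cap B(q,r))\approx r^3$. After summing over $i$ and applying Jensen's inequality we get
\[
V(p,r)^4\lesssim\sum_ir^{-D}\int_{B(p,(K+1)r)}\Omega_i(q,Cr)^4\,d\sigma(q).
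\]
Thus $I\lesssim\sum_i\int_0^C\int_{B(0,C)}\Omega_i^4\,d\sigma\,\frac{dr}r$. By Lemma~\ref{lem:Omega} and the case $k=m=1$ of Theorem~\ref{thm:GL-graphs}, each slice contributes $\lesssim1$. The remaining variables $x_j$ range over a bounded set, so $I\lesssim1$.
\end{proof}

Since $s\ge2$, Theorem~\ref{thm:GL-graphs} follows from Proposition~\ref{prop:Korn} and Lemmas~\ref{lem:G}, \ref{lem:Omega}, \ref{lem:alpha} and~\ref{lem:V}.

\section{Bilateral weak geometric lemma}\label{sect:BWGL}

\subsection{Definitions}
For $p\in E$ and $r>0$ let
\[
b\beta_E(p,r)=r^{-1}\inf_{P\in\calV}\Big\{\sup_{q\in E\cap B(p,r)}\dist(q,P)+\sup_{q\in P\cap B(p,r)}\dist(q,E)\Big\},
\]
with $\sup\emptyset=0$. Clearly
\begin{equation}\label{e:mono}
r\,b\beta_E(p,r)\le r'\,b\beta_E(p',r')\quad\text{if }B(p,r)\subset B(p',r').
\end{equation}

\begin{definition}\label{def:BWGL}
An Ahlfors regular set $E$ satisfies BWGL, with Carleson constants $\gamma(\epsilon)$, if $\Car(\chi_{\{b\beta_E>\epsilon\}})\le\gamma(\epsilon)<\infty$ for all $\epsilon\in(0,1)$.
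\end{definition}

For $m=1$, allowing all affine hyperplanes only decreases $b\beta_E$ and defines the same class of sets, see~\cite[Section~9.4]{NY} and~\cite[Theorem~5.10]{FOR}. So this is the BWGL of~\cite{R}.

\subsection{BWGL for intrinsic Lipschitz graphs}

\begin{theorem}\label{thm:BWGL-graphs}
Every intrinsic $\lambda$-Lipschitz graph $\Gamma$ satisfies BWGL with Carleson constants $C(k,\lambda)\gamma_D(\epsilon)$.
\end{theorem}

\begin{proof}
We start with a standard telescoping argument. For $j\ge0$ set
\[
M_j(p,r)=\sup\{\Omega(q,2^{1-j}r):q\in\Gamma\cap B(p,r)\}.
\]
Let $A_{q,h}$ be a minimizer for $\Omega(q,h)$. For $q\in\Gamma\cap B(p,r)$, apply~\eqref{e:affine} at $q$ to the successive differences of the sequence $A_{p,2r},A_{q,r},A_{q,r/2},\dots$. Since~\eqref{e:affine} also gives $|A_{q,h}(\xi(q))-y(q)|\lesssim h$, we obtain
\begin{equation}\label{e:sup}
\sup_{\Gamma\cap B(p,r)}|y-A_{p,2r}(\xi)|\lesssim r\sum_{j\ge0}2^{-j}M_j(p,r).
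\end{equation}
Consider a plane $P=\{y=A(\xi)\}$. The distance from any point to $P$ is at most $|y-A(\xi)|$. If $q\in P\cap B(p,r)$, then $q'=q\cdot F(q)$ lies in $\Gamma\cap B(p,Cr)$ by~\eqref{e:F}, and $d(q,q')=|y(q')-A(\xi(q'))|$. So~\eqref{e:sup} gives
\begin{equation}\label{e:bbeta-M}
b\beta_\Gamma(p,r)\lesssim\sum_{j\ge0}2^{-j}M_j(p,Cr).
\end{equation}

We have $\Omega(q,h)\lesssim\Omega(q',2h)$ for $q'\in\Gamma\cap B(q,h)$. Therefore
\[
M_j(p,r)^s\lesssim2^{jD}r^{-D}\int_{B(p,3r)}\Omega(q',2^{2-j}r)^s\,d\sigma(q'),
\]
and $\Car(M_j^s)\lesssim2^{jD}$ by Fubini's theorem and Theorem~\ref{thm:GL-graphs}. As $M_j\lesssim1$, there is an integer $N\ge1$ with $2^N\approx1/\epsilon$ such that the terms $j>N$ contribute at most $\epsilon/2$ to the bound~\eqref{e:bbeta-M}. The inequalities of Chebyshev and Minkowski now give
\[
\Car(\chi_{\{b\beta_\Gamma>\epsilon\}})\lesssim\epsilon^{-s}\Big(\sum_{j=0}^N2^{j(D/s-1)}\Big)^s.
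\]
The cases $D<s$, $D=s$ and $D>s$ are the cases $D=3$, $D=4$ and $D\ge5$. In each of them the right side is $\approx\gamma_D(\epsilon)$.
\end{proof}

\subsection{Stability of BWGL}
The next theorem follows the scheme of~\cite[Section~4.3]{R}, which builds on~\cite[Part~IV, Chapter~1]{DS2}. What we add is the bound $\epsilon^{-D}$ for the error terms.

\begin{theorem}\label{thm:stability}
Assume that $E$ has big pieces of a class of uniformly Ahlfors regular sets that satisfy BWGL with Carleson constants $\gamma(\epsilon)$. Then $E$ satisfies BWGL with Carleson constants $C(\gamma(\epsilon/48)+\epsilon^{-D})$.
\end{theorem}

\begin{proof}
Let $E_1,E_2$ be Ahlfors regular and let $h=\dist(\cdot,E_2)$. For $p\in E_1\cap E_2$ set $I_{E_1,E_2}(p,r)=r^{-1}\sup_{E_1\cap B(p,r)}h$. If this exceeds $\epsilon$, there is $q\in E_1\cap B(p,r)$ with $\epsilon r<h(q)<r$. By considering the ball $B(q,h(q)/2)$ we see that
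\[
1\lesssim\int_{E_1\cap B(p,2r)\cap\{h>\epsilon r/2\}}h^{-D}\,d\calH^D.
\]
For $p_0\in E_1\cap E_2$ and $r_0>0$, Fubini's theorem then gives
\begin{multline}\label{e:I}
\int_0^{r_0}\calH^D\big(\{p\in E_1\cap E_2\cap B(p_0,r_0):I_{E_1,E_2}(p,r)>\epsilon\}\big)\frac{dr}r\\
\lesssim\int_{E_1\cap B(p_0,3r_0)\cap\{h>0\}}h^{-D}\int_0^{2h/\epsilon}r^{D-1}\,dr\,d\calH^D\lesssim\epsilon^{-D}r_0^D.
\end{multline}

Let $\calA$ be the family of cubes $Q$ of $E$ such that $b\beta_E(q,r)>\epsilon$ for some $q\in Q$ and some $r\in(\ell(Q)/2,\ell(Q)]$. It suffices to prove a Carleson packing condition for $\calA$ with the stated constant, and for this we may replace $\calA$ by an arbitrary finite subfamily. By~\eqref{e:mono},
\begin{equation}\label{e:A}
b\beta_E(p,r)>\epsilon/8\quad\text{if }p\in Q\in\calA\text{ and }2\ell(Q)<r\le4\ell(Q).
\end{equation}

Given $R\in\Delta$, choose $\widetilde E$ in the class with $\mu(R\cap\widetilde E)\gtrsim\mu(R)$. If $p\in E\cap\widetilde E$, every point of $B(p,r)$ has a nearest point in $\widetilde E$ that belongs to $B(p,2r)$. The triangle inequality then gives
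\[
b\beta_E(p,r)\le2\big(b\beta_{\widetilde E}+I_{E,\widetilde E}+I_{\widetilde E,E}\big)(p,2r).
\]
Let $n_R=\sum_{Q\in\calA,\,Q\subset R}\chi_Q$. With~\eqref{e:I} and~\eqref{e:A} we obtain
\[
\int_{R\cap\widetilde E}n_R\,d\mu\lesssim(\gamma(\epsilon/48)+\epsilon^{-D})\,\mu(R).
\]
Hence $n_R\le N=C(\gamma(\epsilon/48)+\epsilon^{-D})$ on a subset of $R$ of measure at least $c\mu(R)$.

Let $R_i\subset R$ be the maximal cubes for which there are more than $N$ cubes $Q\in\calA$ with $R_i\subset Q\subset R$. Then $\sum_i\mu(R_i)\le(1-c)\mu(R)$ and $n_R\le N+\sum_in_{R_i}$. So the finite number $M=\sup_R\mu(R)^{-1}\int n_R\,d\mu$ satisfies $M\le N+(1-c)M$, that is, $M\le N/c$.
\end{proof}

\subsection{Sharpness}\label{subsect:sharp}

\begin{proposition}\label{prop:sharp}
There is $\lambda=\lambda(k)$ such that for every small $\epsilon>0$ some intrinsic $\lambda$-Lipschitz graph $\Gamma$ satisfies $\Car(\chi_{\{b\beta_\Gamma>c\epsilon\}})\gtrsim\epsilon^{-D}$.
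\end{proposition}

\begin{proof}
Fix $L\in\calL$ and a unit vector $e\in L$, and set $X_0=\V_L\cap B(0,1)$. For $j\ge1$ let $Y_j$ be a maximal $2^{-j}$-separated subset of $X_{j-1}$. Put $r_w=\epsilon2^{-j}$ for $w\in Y_j$, and let $X_j=X_{j-1}\setminus\bigcup_{w\in Y_j}B(w,2r_w)$. Each step removes measure $\lesssim\epsilon^D$, so we can stop at some $N\approx\epsilon^{-D}$ with $|X_N|\ge|X_0|/2$. Distinct points of $Y=Y_1\cup\dots\cup Y_N$ satisfy $d(w,w')\ge r_w+r_{w'}$. Hence
\[
\Big(\V_L\setminus\bigcup_{w\in Y}B(w,r_w)\Big)\cup\{w\cdot(r_we/4):w\in Y\}
\]
satisfies~\eqref{e:cone} with constant $1/3$. Extend it to a graph $\Gamma$ by Theorem~\ref{thm:ext}.

For $w\in Y$, the graph $\Gamma$ contains the sphere $\{q\in\V_L:d(q,w)=r_w\}$ and the point $w\cdot(r_we/4)$. Their images under $\pi$ are a ball of radius $r_w$ in $L^\perp$ and a point at height $r_w/4$ above its center. No affine subspace of codimension $m$ is within $cr_w$ of all these points. Every $p\in X_N\subset\Gamma$ is within $2^{-j}$ of $Y_j$ for each $j\le N$. Thus $b\beta_\Gamma(p,r)\gtrsim\epsilon$ for $p\in X_N$ and $2^{1-N}\le r<2$, which proves the claim.
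\end{proof}

\begin{remark}
By~\cite{CLY2}, see also~\cite[Theorem~1.2]{CLY3}, there is $\lambda$ such that for each $s'<4$ the quantity $\Car(\beta_\Gamma^{s'})$ is unbounded over intrinsic $\lambda$-Lipschitz graphs in $\He^1$. Since $\beta_\Gamma\lesssim b\beta_\Gamma\lesssim1$, this rules out uniform Carleson constants $C\epsilon^{-s'}$ with $s'<4$ when $D=3$.

It also shows that $s=4$ is optimal whenever $m=k$. Indeed, if $u$ defines an intrinsic Lipschitz graph $\Gamma^*\subset\He^1$, then $\varphi(x,t)=(u(x_1,t),0,\dots,0)$ defines one, $\Gamma$, in $\Hek$. By~\eqref{e:dist} and Fubini's theorem, $\Omega_{\Gamma^*}((x_1,t),r)\lesssim\Omega_\Gamma((x,t),Cr)$. For $m<k$, the maps $\varphi=(f(x_1),0,\dots,0)$ reduce the optimality of $s=2$ in the same way to the classical case of Lipschitz functions $f$ on $\R$.
\end{remark}

\section{Corona decompositions}\label{sect:corona}

\subsection{Definitions}
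A family $S\subset\Delta$ is a \emph{stopping time region} with top $T\in S$ if all its cubes are contained in $T$ and if, for each $Q\in S\setminus\{T\}$, the parent and the siblings of $Q$ belong to $S$.

\begin{definition}\label{def:corona}
An Ahlfors regular set $E$ has a corona decomposition by intrinsic $\lambda$-Lipschitz graphs if for each $\tau\in(0,1)$ one can partition $\Delta$ into a family of bad cubes and stopping time regions, in such a way that:
\begin{itemize}
\item[$(a)$] the bad cubes and the tops satisfy a Carleson packing condition, with a constant that may depend on $\tau$,
\item[$(b)$] for each region $S$ there is an intrinsic $\lambda$-Lipschitz graph $\Gamma$ with $\dist(q,\Gamma)\le\tau\ell(Q)$ for all $Q\in S$ and $q\in E\cap B(p_Q,\ell(Q)/\tau)$.
\end{itemize}
\end{definition}

\begin{theorem}\label{thm:corona}
There is $\lambda=\lambda(k)$ such that every set satisfying BWGL has a corona decomposition by intrinsic $\lambda$-Lipschitz graphs.
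\end{theorem}

The stopping time construction, and the principle that repeated tilting of the approximating planes costs area, come from the Euclidean theory~\cite{DS1,DS2}. Metric and parabolic counterparts of the theorem are proved in~\cite{BHS,HHM} using Reifenberg parametrizations. We use projections instead.

\subsection{Projections of vertical planes}
For $W\in\calG$ and $L\in\calL$, let $J_W(L)\in[0,1]$ be the absolute value of the determinant formed by an orthonormal basis of $W$ and one of $L$. It is the Jacobian of both orthogonal projections $W\to L^\perp$ and $L\to W^\perp$, and it vanishes if and only if $W\cap L\neq\{0\}$. Let $P\in\calV$ have direction $W$. The last coordinate of $\Pi_L(v,t)$ is $t$ plus a function of $v$, so
\begin{equation}\label{e:Jac}
|\Pi_L(A)|=J_W(L)\,|A|\quad\text{for Borel sets }A\subset P.
\end{equation}
The singular values of a projection are at most $1$, so
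\begin{equation}\label{e:transv}
\dist(v,W)\ge J_W(L)\,|v|\quad\text{for }v\in L.
\end{equation}
In particular, if $J_W(L)>0$, each coset $q\cdot L$ meets $P$ in exactly one point, which is within $\dist(q,P)/J_W(L)$ of $q$. We denote by $W^\omega$ the symplectic orthogonal of $W$.

\begin{lemma}\label{lem:fibres}
For $W\in\calG$, the function $J_W$ is not identically zero. If $J_W$ and $J_{W'}$ have the same zeros, then either $W'=W$, or $m=k$ and $W'=W^\omega$.
\end{lemma}

A similar two-to-one phenomenon for Rumin's multivectors appears in~\cite{V}.

\begin{proof}
The first claim is the known fact that $W$ has an isotropic complement. To see it, take a $k$-dimensional subspace of $W$. In a suitable symplectic basis $(e_i,f_i)$ it is spanned by $e_1,\dots,e_{a+b},f_1,\dots,f_a$, with $2a+b=k$. The vectors $f_{a+1},\dots,f_{a+b}$ and $e_i+e_{a+b+i}$, $f_i-f_{a+b+i}$, $1\le i\le a$, span an isotropic subspace $\Lambda$ with $\Lambda+W=\Rk$. Now take a complement of $\Lambda\cap W$ in $\Lambda$.

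For the second claim, suppose that $v\in W'\setminus(W\cup W^\omega)$. Then $W\cap v^\omega$ has dimension $2k-m-1$ and embeds in the symplectic space $v^\omega/\R v$, where it has codimension $m-1$. By the first claim it has an isotropic complement there (the zero subspace if $m=1$). The preimage of this complement is some $L\in\calL$ with $v\in L$ and $L\cap W=\{0\}$. So $J_{W'}(L)=0\ne J_W(L)$, a contradiction. Hence $W'\subset W\cup W^\omega$, so $W'\subset W$ or $W'\subset W^\omega$, and we conclude by comparing dimensions.
\end{proof}

The set $\calL$ is an orbit of the unitary group, hence a compact connected analytic manifold, and we give it the invariant probability measure. The function $J_W^2$ is analytic and not identically zero, so its zero set is null. Since $\calG$ is compact and $J$ is continuous on $\calG\times\calL$, it follows that
\begin{equation}\label{e:null}
\sup_{W\in\calG}\operatorname{meas}\{L:J_W(L)<h\}\to0\quad\text{as }h\to0,
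\end{equation}
and that $\|J_W\|_2\approx1$, the norm being that of $L^2(\calL)$. We set $\nu_W=J_W/\|J_W\|_2$. Then $0\le\nu_W\lesssim1$ and $W\mapsto\nu_W\in L^2(\calL)$ is uniformly continuous.

\begin{lemma}\label{lem:chain}
There are $\kappa,\vartheta\in(0,1)$, depending only on $k$, such that for each $W_0\in\calG$ there is $L_0\in\calL$ with the following property. If $W_1,\dots,W_N\in\calG$ satisfy $\angle(W_{i-1},W_i)\le\vartheta$ and $\|\nu_{W_i}-\nu_{W_0}\|_2\le\vartheta$ for $1\le i\le N$, then $J_{W_i}(L_0)\ge\kappa$ for $0\le i\le N$.
\end{lemma}

\begin{proof}
Let $2\kappa=\min_W\max_LJ_W(L)>0$ and let $L_0$ maximize $J_{W_0}$. By uniform continuity there is $h>0$, independent of $W_0$, such that $J_W(L_0)\ge\kappa$ whenever $\angle(W,W_0)\le4h$. By Lemma~\ref{lem:fibres} and compactness, we can choose $\vartheta\le h$ so that $\|\nu_W-\nu_{W_0}\|_2\le\vartheta$ forces $W$ to be within $h$ of $W_0$ or, if $m=k$, of $W_0^\omega$. This settles the case $m<k$, and the case $m=k$ with $\angle(W_0,W_0^\omega)\le3h$. In the remaining case a step of size at most $h$ cannot pass from one neighbourhood to the other, so all the $W_i$ are within $h$ of $W_0$.
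\end{proof}

\subsection{Stopping time regions and their graphs}
Let $E$ satisfy BWGL. It is enough to treat small $\tau$. We take $\tau$ small in terms of $k$ and the regularity constant of $E$, and then $\epsilon\le\tau$ small in terms of $\tau$. Implicit constants depend on neither of them.

Fix $p_0\in E$. Call a cube $Q$ \emph{good} if $b\beta_E(p_Q,\ell(Q)/\epsilon)<\epsilon^2$ and $\dist(p_0,Q)>\ell(Q)$, and \emph{bad} otherwise. Every cube has a bad ancestor. The bad cubes satisfy a Carleson packing condition, with some constant $C_{\rm bad}$. For those failing the first requirement this follows from BWGL and~\eqref{e:mono}, and only boundedly many cubes in each generation fail the second.

For a good cube $Q$ choose $P_Q\in\calV$ such that
\begin{equation}\label{e:PQ}
\dist(q,P_Q)+\dist(q,E)\le\epsilon\ell(Q)\quad\text{for }q\in(E\cup P_Q)\cap B(p_Q,\ell(Q)/\epsilon).
\end{equation}
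Let $W_Q$ be its direction, and write $J_Q=J_{W_Q}$ and $\nu_Q=\nu_{W_Q}$. Suppose that $Q'$ is a good child of a good cube $Q$. Then $P_{Q'}\cap B(p_{Q'},\ell(Q'))$ lies within $3\epsilon\ell(Q')$ of $P_Q$, and its image under $\pi$ contains a ball of radius $\ell(Q')/2$ in $\pi(P_{Q'})$. Hence
\begin{equation}\label{e:angle}
\angle(W_Q,W_{Q'})\lesssim\epsilon.
\end{equation}

Each good cube with a bad parent is declared a top. Given a top $T$, we build $S(T)$ starting from $\{T\}$. If $Q\in S(T)$ and all children $Q'$ of $Q$ are good and satisfy $\|\nu_{Q'}-\nu_T\|_2\le\vartheta$, we add them to $S(T)$. Otherwise we stop at $Q$ and declare its good children to be tops. The regions obtained in this way partition the good cubes. By~\eqref{e:angle} and uniform continuity, if we stop at $Q$ and all its children are good, then
\begin{equation}\label{e:tilt}
\|\nu_{Q'}-\nu_T\|_2\ge\vartheta/2\quad\text{for every child }Q'\text{ of }Q.
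\end{equation}

Fix a region $S=S(T)$. By~\eqref{e:angle} and Lemma~\ref{lem:chain} there is $L_0\in\calL$ with $J_Q(L_0)\ge\kappa$ for all $Q\in S$.

\begin{lemma}\label{lem:graph}
There is an intrinsic $(\lambda,L_0)$-Lipschitz graph $\Gamma$, with $\lambda=\lambda(k)$, that satisfies condition $(b)$ of Definition~\ref{def:corona}.
\end{lemma}

\begin{proof}
Set $h(q)=\inf_{Q\in S}(\ell(Q)+d(q,p_Q))$. Let $X$ be a maximal subset of $E\cap B(p_T,2\ell(T)/\tau)$ whose distinct points satisfy $d(q,q')\ge\tau^3\min(h(q),h(q'))$. If $Q\in S$ and $q\in E\cap B(p_Q,\ell(Q)/\tau)$, then maximality gives $\dist(q,X)\le\tau^3h(q)\le2\tau^2\ell(Q)$. By Theorem~\ref{thm:ext} it remains to check~\eqref{e:cone} for $X$.

Let $q,q'\in X$ and $r=d(q,q')>0$, with $h(q)\le r/\tau^3$, say. Choose $Q'\in S$ with $\ell(Q')+d(q,p_{Q'})<2r/\tau^3$. Let $Q$ be the largest cube of $S$ that contains $Q'$ and has $\ell(Q)\le2r/\tau^3$. Either $\ell(Q)>r/\tau^3$ or $Q=T$, and in both cases $\ell(Q)\ge\tau r/4$. The points $q,q'$ are within $5r/\tau^3\le20\ell(Q)/\tau^4$ of $p_Q$, so~\eqref{e:PQ} applies to them.

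Thus $\pi(q)-\pi(q')$ is within $4\epsilon r/\tau^3$ of its orthogonal projection $v$ on $W_Q$, and $|v|\le r$. The projection of $v$ on $L_0^\perp$ has length at least $\kappa|v|$. Therefore
\[
|y_{L_0}(q)-y_{L_0}(q')|\le\big(\sqrt{1-\kappa^2}+4\epsilon/\tau^3\big)r\le(1-\kappa^2/4)\,r.\qedhere
\]
\end{proof}

For $q\in\Hek$ and $Q\in S$, define $F(q),F_Q(q)\in L_0$ by $q\cdot F(q)\in\Gamma$ and $q\cdot F_Q(q)\in P_Q$. If $q\in B(p_Q,3\ell(Q))$, then $q'=q\cdot F_Q(q)$ lies in $B(p_Q,7\ell(Q)/\kappa)$. So $\dist(q',\Gamma)\le2\tau\ell(Q)$ by~\eqref{e:PQ} and Lemma~\ref{lem:graph}. Since $F(q')=F(q)-F_Q(q)$, we deduce from~\eqref{e:F} and~\eqref{e:PQ} that, for some $C_1\approx1$ and all $Q\in S$,
\begin{align}
|F(q)-F_Q(q)|&\le C_1\tau\ell(Q)&&\text{for }q\in B(p_Q,3\ell(Q)),\label{e:FFQ}\\
\dist(q,E)&\le C_1\tau\ell(Q)&&\text{for }q\in\Gamma\cap B(p_Q,3\ell(Q)).\label{e:back}
\end{align}

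\subsection{Packing of the tops}
For a good cube $Q$ set
\[
A_Q=\{q\in P_Q:\dist(q,Q)\le\sqrt\tau\,\ell(Q)\}\quad\text{and}\quad a(Q)=\|J_Q\|_2\,|A_Q|.
\]
By~\eqref{e:Jac} we have $|\Pi_L(A_Q)|=a(Q)\nu_Q(L)$. By~\eqref{e:PQ} the set $A_Q$ contains $P_Q\cap B(p_Q,c_0\ell(Q)/2)$, and so $a(Q)\approx\mu(Q)$.

\begin{proposition}\label{prop:area}
Let $\calF$ be a finite partition of $T$ into cubes whose parents belong to $S(T)$, and let $\calF_1\subset\calF$ consist of good cubes. Then
\[
a(T)\le\sum_{Q\in\calF_1}\Big(1-\frac12\|\nu_Q-\nu_T\|_2^2\Big)a(Q)+C\sum_{Q\in\calF\setminus\calF_1}\mu(Q)+o(1)\,a(T),
\]
where $o(1)\to0$ as $\tau\to0$, at a rate depending only on $k$ and the regularity constant of $E$.
\end{proposition}

\begin{proof}
For any cube $Q$ let $N_Q=\{q\in\Hek:\dist(q,Q)\le2C_1\tau\ell(Q)\}$. By~\eqref{e:proj-ball}, $|\Pi_L(N_Q)|\lesssim\mu(Q)$ for every $L$. If $Q$ is good and $J_Q(L)\ge\tau^{1/4}$, then for each $q\in N_Q$ the coset $q\cdot L$ meets $P_Q$ within $C\tau^{3/4}\ell(Q)$ of $q$, hence in $A_Q$. In that case
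\begin{equation}\label{e:upper}
|\Pi_L(N_Q)|\le a(Q)\nu_Q(L).
\end{equation}

Write $\ell=\ell(T)$ and let $A'=\{q\in A_T:\dist(q,E\setminus T)>\sqrt\tau\,\ell\}$. Take a maximal $4\sqrt\tau\,\ell$-separated subset of $A_T\setminus A'$. The balls of radius $2\sqrt\tau\,\ell$ around its points are disjoint, have $\mu$-measure $\gtrsim(\sqrt\tau\,\ell)^D$, and lie within $3\sqrt\tau\,\ell$ of both $T$ and $E\setminus T$. The doubled balls cover $A_T\setminus A'$. So~\eqref{e:boundary} gives
\begin{equation}\label{e:core}
|A_T\setminus A'|\lesssim\tau^{c_1/2}\mu(T).
\end{equation}

We claim that
\begin{equation}\label{e:cover}
\Pi_L(A')\subset\bigcup_{Q\in\calF}\Pi_L(N_Q)\quad\text{if }J_T(L)\ge\tau^{1/4}.
\end{equation}
Let $q\in A'$. As $q\in P_T$, the map $M:L\to L_0$ given by $Mv=F_T(q\cdot v)$ is linear, and $|Mv|\ge\tau^{1/4}|v|$ by~\eqref{e:transv}. By~\eqref{e:FFQ}, the continuous map $v\mapsto M^{-1}(F_T(q\cdot v)-F(q\cdot v))$ sends the ball $\{v\in L:|v|\le C_1\tau^{3/4}\ell\}$ into itself. Brouwer's theorem provides a fixed point $v$. Then $F(q\cdot v)=0$, that is, $g=q\cdot v\in\Gamma$.

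Let $p\in E$ be a nearest point to $g$. By~\eqref{e:back} we have $d(g,p)\le C_1\tau\ell$. Thus $d(q,p)<\sqrt\tau\,\ell$, and so $p\in T$. Now descend along the cubes $Q\in S(T)$ that contain $p$. If $d(g,p)\le C_1\tau\ell(\widehat Q)$ for the parent $\widehat Q$ of $Q$, then $g\in B(p_Q,3\ell(Q))$, and~\eqref{e:back} gives $d(g,p)\le C_1\tau\ell(Q)$. By induction this bound holds for the parent of the cube $Q\in\calF$ that contains $p$. So $g\in N_Q$. Since $\Pi_L(g)=\Pi_L(q)$, this proves~\eqref{e:cover}.

From~\eqref{e:upper}, \eqref{e:core} and~\eqref{e:cover} we obtain, for every $L\in\calL$,
\begin{multline*}
a(T)\nu_T(L)\le\sum_{Q\in\calF_1}a(Q)\nu_Q(L)+C\sum_{Q\in\calF\setminus\calF_1}\mu(Q)\\
+C\tau^{c_1/2}\mu(T)+C\sum_{Q\in\calF_1\cup\{T\}}\mu(Q)\,\chi_{\{J_Q<\tau^{1/4}\}}(L).
\end{multline*}
We multiply by $\nu_T(L)$ and integrate over $\calL$. The proposition follows from~\eqref{e:null} and the identity $\int\nu_Q\nu_T=1-\frac12\|\nu_Q-\nu_T\|_2^2$.
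\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:corona}]
Only the packing condition for the tops remains. Fix $R\in\Delta$ and $j\in\Z$. Let $\calT$ be the finite family of tops $T\subset R$ with $\ell(T)>2^j$, and set $\Sigma=\sum_{T\in\calT}a(T)$.

For $T\in\calT$, let $\calF(T)$ consist of the maximal cubes $Q\subset T$ such that $Q\notin S(T)$ or $\ell(Q)=2^j$. It is a finite partition of $T$ into cubes whose parents lie in $S(T)$. In particular no cube belongs to two of these families. Let $\calF_1(T)$ consist of those $Q\in\calF(T)$ with $\ell(Q)>2^j$ that are good and have no bad sibling. These cubes belong to $\calT$ and satisfy $\|\nu_Q-\nu_T\|_2\ge\vartheta/2$ by~\eqref{e:tilt}. Every other cube of $\bigcup_T\calF(T)$ lies in $\Delta_j$, is bad, or has a bad sibling. So the measures of these other cubes add up to at most $C(1+C_{\rm bad})\mu(R)$.

Summing Proposition~\ref{prop:area} over $T\in\calT$ gives
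\[
\Sigma\le\big(1-\vartheta^2/8+o(1)\big)\Sigma+C(1+C_{\rm bad})\mu(R).
\]
For small $\tau$ we have $o(1)\le\vartheta^2/16$, and hence $\Sigma\lesssim(1+C_{\rm bad})\mu(R)$. We conclude by letting $j\to-\infty$.
\end{proof}

\section{BWGL is equivalent to iterated big pieces}\label{sect:final}

We need the following special case of two results of S.~Bortz, J.~Hoffman, S.~Hofmann, J.~L.~Luna-Garcia and K.~Nystr\"om, which are valid in general metric spaces.

\begin{theorem}[{\cite[Theorems~1.1 and~1.2]{BHHLN}}]\label{thm:BHHLN}
Let $\mathcal E$ be a class of uniformly Ahlfors regular sets. Assume that $E$ has a corona decomposition as in Definition~\ref{def:corona}, with the sets $\Gamma$ taken in $\mathcal E$. Then $E$ has big pieces of sets that have big pieces of $\mathcal E$, with uniform constants. If moreover $s'\ge1$ and $\sup_{\Gamma\in\mathcal E}\Car(\beta_\Gamma^{s'})<\infty$, then $\Car(\beta_E^{s'})<\infty$.
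\end{theorem}

In~\cite{BHHLN} the geometric lemma is written in the equivalent dyadic form. For our $L^1$-based numbers, the restriction on the exponents imposed there reads $1-1/s'+1/D>0$, and so it holds.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We have $\gamma_D(\epsilon/48)+\epsilon^{-D}\lesssim\gamma_D(\epsilon)$. So $(i)\Rightarrow(iii)$ follows from Theorem~\ref{thm:BWGL-graphs} and $j$ applications of Theorem~\ref{thm:stability}. The implication $(ii)\Rightarrow(iv)$ is Theorem~\ref{thm:corona}, and $(iv)\Rightarrow(v)$ is the first part of Theorem~\ref{thm:BHHLN}. The implications $(iii)\Rightarrow(ii)$ and $(v)\Rightarrow(i)$ are trivial. Finally, $(iv)$ implies $\Car(\beta_E^s)<\infty$ by Theorem~\ref{thm:GL-graphs} and the second part of Theorem~\ref{thm:BHHLN}.
\end{proof}

\begin{remark}
All the implications are quantitative. For instance, if $E$ has BPiLG with parameters $\lambda$ and $\theta$, then the constant in $(iii)$ depends only on $k$, $\lambda$, $\theta$ and the regularity constant of $E$. We do not know whether the logarithm in $\gamma_4$ is needed, and we do not address whether the strong geometric lemma with exponent $s$ implies BWGL.
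\end{remark}

\end{document}
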